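\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\,{:}#1{:}\,}

\begin{document}

\title{Stochastic Quantization of an Asymptotically Free\\ Tensor Field Theory at Every Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quartic melonic tensor field theory $T^4_5$ is just renormalizable and asymptotically free. Its Langevin equation is therefore scaling critical, and the general theories of singular stochastic equations do not apply to it. We prove that the renormalized equation has a pathwise ultraviolet limit, globally in time and with no smallness condition on the coupling. Uniformly in the cutoff, solutions come down from infinity and reach equilibrium exponentially fast in total variation. It follows that, for every value of the invariant scale $\Lambda$, the Gibbs measures converge to a non-Gaussian measure with a spectral gap. The proof is a multiscale analysis of the intermediate field. Its small parameter is the running coupling at a scale set by the size of the solution.
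\end{abstract}

\section{Introduction}

The loop vertex expansion \cite{R07} controls a quartic interaction through an intermediate field. Gurau and Rivasseau \cite{GR} made it compatible with renormalization by slicing the momenta. They proposed to pass from their vector model to superrenormalizable, and then to just renormalizable, combinatorial field theories. The first stage was carried out, at small coupling, for the quartic melonic tensor theories $T^4_3$ and $T^4_4$ \cite{DR,RV19}. The next model, $T^4_5$, is just renormalizable and asymptotically free. Rivasseau and Vignes-Tourneret \cite{RV21} singled it out as a step towards four dimensional Yang--Mills theory, and as a challenge both for functional integration and for stochastic quantization.

Stochastic quantization \cite{PW} obtains a Euclidean measure as the equilibrium of a Langevin equation. The solution theories of \cite{DPD,Hai,GIP} require this equation to be subcritical, which means that the field theory is superrenormalizable. In that class, Chandra and Ferdinand \cite{CF} obtained local in time solutions and tightness of the measures for real versions of $T^4_3$ and $T^4_4$. Theirs is the closest earlier work. Song, Weber and Wulkenhaar \cite{SWW} solved the Grosse--Wulkenhaar dynamics in two dimensions.

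Much less is known at criticality. The weak coupling limit of the anisotropic KPZ equation is Gaussian \cite{CET}. The critical stochastic heat flow \cite{CSZ} is a limit in law for a linear equation. The asymptotically free Gross--Neveu model \cite{GK,FMRS} is Fermionic and has no large field problem. We know of no just renormalizable Bosonic theory whose Langevin equation has been shown to have an interacting limit.

In this paper we construct such a limit for $T^4_5$. We also prove ergodicity, and obtain the Euclidean measure at arbitrary coupling. The argument has three parts.
\begin{itemize}
\item The intermediate field obeys a Volterra equation in time whose kernel is the logarithmically divergent bubble. We invert this equation exactly. What remains is either subcritical or proportional to the running coupling.
\item The running coupling is small at short times. This replaces the positive power of time on which subcritical fixed point arguments rely.
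\item A large field only probes short times. It therefore follows the noiseless equation, and the noiseless equation has a maximum principle in operator norm.
\end{itemize}

Several ingredients are borrowed. Summing the chain of bubbles is classical for vector models \cite{CJP}, and closed melonic equations were studied in \cite{SPVW,LOR}. Subtracting explicit rough terms goes back to \cite{DPD}. Operator norm bounds on Wiener chaoses are used in \cite{DNY,CF}. Coming down from infinity is due to \cite{MW}, and was derived from a maximum principle at a field dependent scale in \cite{MoW}. Our route from there to ergodicity adapts \cite{TW,HM}.

Section 2 defines the model and states the results, which are proved in section 3. Appendix A constructs the bare parameters. Appendix B recalls the standard estimates that we use.

\section{The Model}

Let $I_N=\{-N,\dots,N\}$. The field is a complex tensor $\psi=(\psi_p)$, $p\in I_N^5$, which we also view as a function on the torus $\mathbb T^5$. We write $|p|=\max_c|p_c|$, $p^2=\sum_cp_c^2$ and $\jb p=2+|p|$. Once a color $c\in\{1,\dots,5\}$ is chosen we write $p=(a,q)$, with $a=p_c$ and $q\in I_N^4$. A tensor $x$ then becomes a rectangular matrix $x^{[c]}=(x_{aq})$. Put
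\[
M^c(x,x')=\tfrac12\bigl(x^{[c]}x'^{[c]*}+x'^{[c]}x^{[c]*}\bigr),\qquad M^c(x)=M^c(x,x),\qquad M=(M^1,\dots,M^5).
\]
For five Hermitian matrices $u=(u^1,\dots,u^5)$ we set $u\cdot x=\sum_cu^cx$, where $u^c$ acts on the index of color $c$. A sequence indexed by $a$ is identified with five equal diagonal matrices. Our basic norms are built from the operator norm:
\[
|x|=\max_c\|x^{[c]}\|,\qquad |u|=\max_c\|u^c\| .
\]

The $T^4_5$ measure with cutoff $N$ is the probability measure
\[
d\nu_N\propto\exp\Bigl(-B_N\Bigl[\sum_p(p^2+5\mu_N)|\psi_p|^2+\frac12\sum_c{\rm Tr}\,M^c(\psi)^2\Bigr]\Bigr)\,d\psi .
\]
It is reversible for the Langevin equation
\begin{equation}\label{eq:langevin}
d\psi=-\sigma\cdot\psi\,dt+\sqrt2\,dW,\qquad \sigma^c_{ab}=B_N\bigl[(a^2+\mu_N)\delta_{ab}+M^c(\psi)_{ab}\bigr].
\end{equation}
The $W_p$, $p\in\mathbb Z^5$, are independent two-sided complex Brownian motions with $\E|W_p(1)|^2=1$, the same for all $N$. The matrices $\sigma$ are the intermediate field. The bare field $\varphi(t)=B_N^{1/2}\psi(t/B_N)$ solves
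\[
\partial_t\varphi=(\Delta-5\mu_N)\varphi-B_N^{-1}M(\varphi)\cdot\varphi+\text{white noise}.
\]
Thus $1/B_N$ is the bare coupling, and $B_N$ is also the renormalization of the wave function and of time.

For a sequence $s_a$ write $s_p=\sum_cs_{p_c}$ and $G_p=1/s_p$, and define $s_q$ likewise for four indices. We call $(B_N,\mu_N)$ \emph{admissible} if for large $N$ there are numbers $s_a=s^N_a$, $a\in I_N$, with the following properties. Setting
\[
r_a=a^2+\mu_N+\sum_{q\in I_N^4}G_{aq}-\frac{s_a}{B_N},
\]
both $s_a$ and $r_a$ converge for each $a$ as $N\to\infty$, and uniformly in $N$
\begin{equation}\label{eq:adm}
B_N\asymp\log N,\qquad s_a\asymp\jb a^2\log\jb a,\qquad |r_a|\le C/\jb a .
\end{equation}
The equation $r=0$ is the melonic equation for the propagator $G$. The constants in \eqref{eq:adm} may be arbitrarily large, and all asymptotically free trajectories of the coupling are allowed:

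\begin{prop}\label{prop:bare}
There is a universal constant $b$ such that, for every $\Lambda>0$, there are admissible parameters with $B_N=2\pi^2\log(N/\Lambda)+b\log\log N+o(1)$.
\end{prop}

This is proved in appendix A, where an arbitrary real mass parameter is included. Large $\Lambda$ means strong coupling. From now on we fix admissible parameters and usually drop the index $N$.

Let $(H_\tau x)_p=e^{-s_p\tau}x_p$. We introduce four stationary processes. The first two are
\[
z(t)=\sqrt2\int_{-\infty}^tH_{t-t'}\,dW(t'),\qquad \xi=M(z)-\E M(z).
\]
The other two are defined by
\begin{gather}
\frac{U^c_{ab}(t)}B+\int_0^\infty\Pi_{ab}(\tau)\,U^c_{ab}(t-\tau)\,d\tau=\xi^c_{ab}(t),\qquad
\Pi_{ab}(\tau)=\sum_q(G_{aq}+G_{bq})\,e^{-(s_{aq}+s_{bq})\tau},\label{eq:U}\\
y(t)=-\int_{-\infty}^tH_{t-t'}\,(U\cdot z)(t')\,dt' .\nonumber
\end{gather}
We will see that $U$, and hence $y$, is adapted. Write $\psi=z+y+w$ and $\sigma=s+U+v$. Then \eqref{eq:langevin} is equivalent to
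\begin{align}
\partial_tw&=-s\cdot w-v\cdot z-(v+U)\cdot(w+y),\label{eq:w}\\
v/B&=f+2M(z,w)+M(w+y),\qquad f=r+\xi-U/B+2M(z,y).\label{eq:v}
\end{align}

Here are the results. In both theorems $N\ge N_0$, where $N_0$ depends only on the admissible family.

\begin{theorem}\label{thm:dyn}
Let $t_*>0$.
\begin{enumerate}
\item[(i)] There is a random variable $L_*$, which depends only on $N$ and the noise and has all moments bounded uniformly in $N$, such that every solution of \eqref{eq:langevin} on $[0,\infty)$ satisfies
\[
|w(t)|\le C\max(L_*,t^{-1/2}),\qquad 0<t\le t_* .
\]
\item[(ii)] Let $w(0)$ be the restriction to $I_N^5$ of a fixed element of $H^1(\mathbb T^5)$. As $N\to\infty$, $\psi$ converges in probability in $C([0,t_*],H^{-2}(\mathbb T^5))$. Each entry of $\sigma$ converges in probability as a distribution in time.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:eq}
Let $\mathsf P^N_t$ be the transition kernel of \eqref{eq:langevin}.
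\begin{enumerate}
\item[(i)] There are $c,C>0$, independent of $N$, with $\sup_x\|\mathsf P^N_t(x,\cdot)-\nu_N\|_{TV}\le Ce^{-ct}$.
\item[(ii)] The measures $\nu_N$ converge weakly on $H^{-2}(\mathbb T^5)$ to a measure $\nu$. All Schwinger functions converge, and the stationary dynamics converge in law. The limits in Theorem \ref{thm:dyn} approach $\nu$ at the rate in (i). For polynomials $F$ in finitely many modes, ${\rm Var}_\nu F\le C\int|\nabla F|^2d\nu$.
\item[(iii)] The measure $\nu$ is not Gaussian. With the limiting values of $G$ and $r$, for every color and all $a,b$,
\begin{equation}\label{eq:constraint}
\sum_{|q|\le K}\bigl(\psi_{aq}\bar\psi_{bq}-\delta_{ab}G_{aq}\bigr)\longrightarrow-\delta_{ab}\,r_a\qquad\text{in $\nu$-probability as $K=2^j\to\infty$.}
\end{equation}
\end{enumerate}
\end{theorem}

By \eqref{eq:constraint} the limit lives on infinitely many quadrics, like a nonlinear sigma model.

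\section{Proof of Theorems \ref{thm:dyn} and \ref{thm:eq}}

Subsection \ref{ss:bubble} inverts the Volterra operator and subsection \ref{ss:gauss} bounds the explicit processes. Subsection \ref{ss:window} solves the equation on one short time interval. Theorem \ref{thm:dyn} follows in subsections \ref{ss:final} and \ref{ss:limit}, and Theorem \ref{thm:eq} in subsection \ref{ss:eq}.

The scales $k,l,n,K,L$ are powers of $2$. For a matrix or a tensor, $P_k$ keeps the entries whose indices all have modulus at most $k$. We set $\Delta_1=P_1$ and $\Delta_k=P_k-P_{k/2}$. The multi-indices kept by $\Delta_k$ form the \emph{slice} $k$, with indicator $1_k$. Put
\[
\beta_k=\log(2\min(k,N)),\qquad\lambda_k=\beta_kk^2,\qquad\theta_{kl}=\min\bigl(1,(k/l)^{1/2}\bigr).
\]
On slice $k$ we have $s_p\asymp\lambda_k$.

A tensor product of five matrices acts on $x^{[c]}$ by left and right multiplication. The operators $P_k$ and $H_\tau$ are such products, and $\Delta_kH_\tau$ is a sum of five of them. So $P_k$ and $H_\tau$ are contractions for $|\cdot|$, and
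\[
|u\cdot x|\le5|u||x|,\qquad|M(x,x')|\le|x||x'|,\qquad|\Delta_kH_\tau x|\le5e^{-c\lambda_k\tau}|x| .
\]
We also have $|x|\le\|x\|_{\ell^2}$ and $\|P_kx\|_{\ell^2}\le(2k+1)^{1/2}|x|$.

For $l\le k$ let $x^{kl}=P_kx$. For $l>k$ let $x^{kl}$ be the restriction of $x$ to momenta with one index in slice $l$ and the other four of modulus at most $k$. Conservation of indices gives
\begin{equation}\label{eq:supp}
\Delta_k(\Delta_lu\cdot x)=\Delta_k(\Delta_lu\cdot x^{kl}),\qquad\Delta_lM(x,\Delta_kx')=\Delta_lM(x^{kl},\Delta_kx').
\end{equation}

Fix a small absolute constant $\eps>0$. On an interval $J=[t_0,t_0+T]$ we use the norms
\begin{gather*}
\|F\|_+=\sup|F|+\sup\,(T/h)^\eps|F(t+h)-F(t)|,\\
\|F\|_-=\sup\frac{(T/h)^{1-\eps/2}}T\Bigl|\int_t^{t+h}F\Bigr|,\qquad\|F\|_8=\Bigl(\frac1T\int_J|F|^8\Bigr)^{1/8}.
\end{gather*}
Let $\cI F(t)=\int_{t_0}^tH_{t-t'}F(t')\,dt'$. For any bounded bilinear product, and for $\lambda_kT\ge c$, appendix B gives
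\begin{gather}
\|FF'\|_-\le C\|F\|_-\|F'\|_+,\label{eq:young}\\
\begin{gathered}
\|\Delta_k\cI F\|_8\le C\lambda_k^{-1}\|\Delta_kF\|_8,\\
\|\Delta_k\cI F\|_+\le C\lambda_k^{-1}\min\bigl((\lambda_kT)^{2\eps}\|\Delta_kF\|_-,\ (\lambda_kT)^{1/8+\eps}\|\Delta_kF\|_8\bigr).
\end{gathered}\label{eq:schauder}
\end{gather}
Constants $c,C$ may depend on the admissible family and on $t_*$. They do not depend on $N$, on the scales or on the initial condition.

\subsection{The chain of bubbles}\label{ss:bubble}

Define the bubble of slice $k$, the running coupling, and a Volterra operator acting on functions that vanish before $t_0$:
\[
\pi_k(\tau)=2\sum_q\frac{1_k(q)}{s_q}e^{-2s_q\tau},\qquad g_k=\frac1B+\sum_{|q|>k}\frac1{s_q^2},\qquad D_kF=\frac FB+\sum_{l>k}\pi_l*F .
\]
A full slice $l$ contributes $\asymp\beta_l^{-2}$ to $g_k$. Hence
\begin{equation}\label{eq:af}
g_k\asymp1/\beta_k,\qquad0\le1/g_{2k}-1/g_k\le C .
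\end{equation}
This is asymptotic freedom. In particular $\sum_qs_q^{-2}\le C$.

\begin{lemma}\label{lem:volterra}
There is a decreasing function $\rho_k\ge0$ such that
\[
D_k^{-1}F=\frac F{g_k}+\int_0^\infty\bigl(F-F(\cdot-h)\bigr)\rho_k(h)\,dh .
\]
If $\beta_k$ is large enough, then $\int_h^\infty\rho_k\le C\log(2+1/(\lambda_kh))$. As $N\to\infty$, the quantities $g_k$ and $\int_h^\infty\rho_k$ converge, and $\rho_k(h)$ converges for almost every $h$.
\end{lemma}

\begin{proof}
The Laplace symbol of $D_k$ is
\[
\hat D_k(\lambda)=\frac1B+\sum_{|q|>k}\frac2{s_q(\lambda+2s_q)} .
\]
It decreases between its poles, so its zeros are simple and negative and its reciprocal has negative residues. Thus $1/\hat D_k=B-\hat\rho_k$, where $\rho_k$ is a positive combination of decaying exponentials. Since $\hat D_k(0)=g_k$, this proves the formula, and
\[
\int_0^\infty(1-e^{-\lambda h})\rho_k(h)\,dh=1/\hat D_k(\lambda)-1/g_k .
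\]
Take the smallest $l\ge k$ with $\lambda\le\lambda_l$. Then $\hat D_k(\lambda)\ge\hat D_l(\lambda)\ge g_l-C\beta_l^{-2}$. By \eqref{eq:af}, the right hand side above is at most $C\log(2l/k)$. The choice $\lambda=1/h$ gives the bound.

Finally $\hat D_k(\lambda)$ converges for each $\lambda\ge0$. By the continuity theorem for Laplace transforms the convex decreasing functions $\int_h^\infty\rho_k$ converge. Hence their derivatives converge almost everywhere.
\end{proof}

The same partial fraction argument shows that \eqref{eq:U} is solved by a causal convolution. The Fourier symbol of its left hand side is
\[
\hat D_{ab}(\omega)=\frac1B+\sum_qG_{aq}G_{bq}\,\frac{s_{aq}+s_{bq}}{s_{aq}+s_{bq}+i\omega} .
\]
Every term has positive real part. Keeping $1/B$ and the terms with $|q|>|a|+|b|+|\omega|$, and using \eqref{eq:af}, we get
\begin{equation}\label{eq:symbol}
|\hat D_{ab}(\omega)|^{-1}\le C\log(2+|a|+|b|+|\omega|).
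\end{equation}

\subsection{The Gaussian estimates}\label{ss:gauss}

For $\tau=t-t'\ge0$ consider the random linear map
\[
A_k(t,t')u=2M\bigl(z(t),\Delta_kH_\tau(u\cdot z(t'))\bigr).
\]
By Wick's theorem $A_k=A'_k+A''_k+\tilde A_k$, where $\tilde A_k$ is centered and
\begin{align}
(A'_ku)^c_{ab}&=u^c_{ab}\sum_q\bigl(1_k(a,q)G_{bq}+1_k(b,q)G_{aq}\bigr)e^{-(s_{aq}+s_{bq})\tau},\label{eq:A1}\\
(A''_ku)^c_{ab}&=2\delta_{ab}\sum_{p:\,p_c=a}1_k(p)\,G_p\,e^{-2s_p\tau}\sum_{c'\ne c}u^{c'}_{p_{c'}p_{c'}} .\label{eq:A2}
\end{align}
Note that $\sum_kA'_k$ multiplies the entry $(a,b)$ by $\Pi_{ab}(\tau)$.

In this subsection $J$ is any unit interval. We write $X\preceq Y$ if $\|X\|_{L^m(\mathbb P)}\le C_m\mathsf K^{O(\eps)}Y$ for all $m$. Here $\mathsf K$ is the largest scale in the formula, and the constant in $O(\eps)$ is absolute.

Suppose that a process is $\preceq Y$ at fixed times, with $Y\ge\mathsf K^{-C}$, and that its increments are $\preceq\mathsf K^Ch^{1/4}$. Then interpolation and Kolmogorov's criterion show that its H\"older norm of exponent $2\eps$ is $\preceq Y$. The crude bound on increments holds for $z$, for $\tilde A_k$ and for the time integrals below, by counting modes. For these we therefore work at fixed times.

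\begin{lemma}\label{lem:gauss}
\begin{enumerate}
\item[(a)] $\|z^{kl}\|_+\preceq k\theta_{kl}$. Moreover, outside an event of probability $Ce^{-cK}$, for all $k\ge K$, all $l$ and all times in $[0,t_*+1]$,
\begin{equation}\label{eq:sharp}
|z^{kl}(t)|+(\lambda_{k\vee l}h)^{-\eps}|z^{kl}(t+h)-z^{kl}(t)|\le Ck\beta_k^{-1/2}\theta_{kl}.
\end{equation}
\item[(b)] The map $e^{c\lambda_k\tau}\Delta_n\tilde A_k\Delta_l$ has norm $\preceq k\theta_{kl}\theta_{kn}$. The same bound holds for its $\eps$-H\"older norm in $(t,t')$ on unit squares.
\item[(c)] $\|\Delta_lU\|_-\preceq l^{1/2}$. If $|p|\le l/2$, then $\|(\Delta_lU\cdot z)_p\|_-\preceq l^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $l>k$. For each color, $z^{kl}$ is a Gaussian matrix with at most $Clk^3$ nonzero rows and columns and with variances at most $C/\lambda_l$. The same is true of $\Delta_kz$ with $l=k$. Apply \eqref{eq:gmatrix}, and sum over slices to treat $P_kz$. For $m\le k\vee l$ this bounds the $L^m$ norm of $|z^{kl}(t)|$ by $Ck\beta_k^{-1/2}\theta_{kl}$. For larger $m$ the constant depends on $m$. Increments gain a factor $(\lambda_{k\vee l}h)^{1/2}$. The first claim follows.

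For the second, cut time into intervals of length $1/\lambda_{k\vee l}$. On each of them use Kolmogorov's criterion, whose constant is bounded for large $m$, and Markov's inequality with $m=k\vee l$. Then \eqref{eq:sharp} fails for a given pair $k,l$ with probability at most $C\lambda_{k\vee l}e^{-k\vee l}$. This sums to $Ce^{-cK}$.

(b) Let $d$ be the multiplier of $e^{c\lambda_k\tau}\Delta_kH_\tau$. It is a sum of five products of bounded functions of one index. We bound one of the two adjoint terms in $M^c$, for one color of $u$.

Let $a'$ be the free index of $z(t)$, and let $b'$ be the index of $z(t')$ contracted with $u$. By \eqref{eq:supp}, $a'$ lies in slice $n$ if $n>k$, $b'$ lies in slice $l$ if $l>k$, and in every other case an index has modulus at most $k$. We shall use $\sum_bG_{bq}\le C/\jb q$. If one index lies in a slice $l>k$, this improves by a factor $\theta_{kl}^2$.

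If $u$ has color $c$, the term is a sum of five matrices $d'uX$. Here $d'$ is diagonal and bounded, and
\[
X_{b'a'}=\sum_qd''_q\wick{z_{b'q}(t')\bar z_{a'q}(t)},\qquad
\E\|X\|_{HS}^2\le C\theta_{kl}^2\theta_{kn}^2\sum_{q\in I_k^4}\jb q^{-2}\le Ck^2\theta_{kl}^2\theta_{kn}^2 .
\]
Hypercontractivity gives the higher moments.

If $u$ has another color, the entry $(a,a')$ of the term is $\sum_{b,b'}X_{aa',bb'}u_{bb'}$, with
\[
X_{aa',bb'}=\sum_{q\in I_k^3}d_{abq}\wick{z_{ab'q}(t')\bar z_{a'bq}(t)} .
\]
The summands for different $q$ are independent, and each has orthogonal entries. The variances along a row or a column of $X$ add up to at most
\[
C\theta_{kl}^2\theta_{kn}^2\sum_{q\in I_k^3}\jb q^{-2}\le Ck\,\theta_{kl}^2\theta_{kn}^2 .
\]
All the variances of a single summand add up to at most $C\theta_{kl}^2\theta_{kn}^2\log^2(2k)$. So \eqref{eq:rosenthal} gives $\|X\|\preceq k^{1/2}\theta_{kl}\theta_{kn}$. The rows $|b|\le k$ of $u$ have Hilbert--Schmidt norm at most $(2k+1)^{1/2}|u|$, and (b) follows.

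(c) Fix a color and write $U_{ab}=\sum_qU^q_{ab}$, where $U^q_{ab}$ is the response in \eqref{eq:U} to $\wick{z_{aq}\bar z_{bq}}$. The spectral measure of this source is $G_{aq}G_{bq}$ times the Cauchy law of width $s_{aq}+s_{bq}$. Let $(a,b,q)$ lie in slice $K$ and let $h\le1$. By \eqref{eq:symbol},
\[
\|U^q_{ab}(t)\|_{L^2}+\frac1{\min(h,1/K)}\Bigl\|\int_t^{t+h}U^q_{ab}\Bigr\|_{L^2}\le C(G_{aq}G_{bq})^{1/2}\log(2K).
\]
For $K\ge l$, let $U_{l,K}$ be the part of $\Delta_lU$ coming from slice $K$. Apply \eqref{eq:rosenthal} to the sum over $q$, using $\sum_qs_q^{-2}\le C$ and $\sum_aG_{aq}\le C$. The $L^m$ norm of $|\int_t^{t+h}U_{l,K}|$ is at most
\[
C_m\,l^{1/2}K^{\eps/8}\min(h,1/K)\le C_m\,l^{1/2}K^{-\eps/8}h^{1-\eps/4}.
\]
By Kolmogorov's criterion, $\|U_{l,K}\|_-$ has $L^m$ norm at most $C_ml^{1/2}K^{-\eps/8}$. Summing over $K$ proves the first claim.

In the second claim, the slices $K>l^{16/\eps}$ contribute $\preceq l^{-1/2}$, by \eqref{eq:young} and (a). For $p=(a,q)$ the rest is $\sum_{b,q'}U^{q'}_{ab}z_{bq}$, with $b$ in slice $l$. Fix the time. The terms with $q'\ne q$ are orthogonal, because they transform differently under the phase rotations of the individual modes. Their variances add up to at most $Cl^{-1}\log^2(2l)$. The terms with $q'=q$ have $L^2$ norms adding up to at most $Cl^{-1}\log(2l)$. Hypercontractivity and integration in time conclude.
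\end{proof}

\begin{lemma}\label{lem:trees}
We have $\|\Delta_ky\|_+\preceq k^{-1/2}$, $\ \|\Delta_k(U\cdot y)\|_-\preceq k^{1/2}$ and $\|\Delta_kf\|_+\preceq k^{-1/2}$.
\end{lemma}

\begin{proof}
Integrals from $-\infty$ are cut into unit intervals. Their contributions are summed in $L^m(\mathbb P)$, using stationarity and the exponential decay.

By \eqref{eq:supp}, \eqref{eq:young} and Lemma \ref{lem:gauss},
\[
\|\Delta_k(\Delta_lU\cdot z)\|_-\preceq l^{1/2}k\theta_{kl}\le k^{3/2}.
\]
For $l>k$, part (c) and the $\ell^2$ norm give the alternative bound $k^{5/2}l^{-1/2}$. Use the first bound for $l\le k^{10}$ and the second beyond. Then \eqref{eq:schauder} gives the estimate on $y$.

For $p$ in slice $k$ and $l\le k$, the Cauchy--Schwarz inequality gives $\|(\Delta_lU\cdot z)_p\|_-\preceq l^{1/2}$. Together with (c), this yields $\|y_p\|_+\preceq k^{-3/2}$. Hence $\|y^{kl}\|_+\preceq\min(l^{-1/2},k^2/l)$ for $l>k$. The estimate on $U\cdot y$ now follows from \eqref{eq:supp} and \eqref{eq:young}.

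In $f$, the contribution of $\sum_kA'_k$ cancels $\xi-U/B$, by \eqref{eq:U}. We are left with
\begin{equation}\label{eq:f}
f(t)=r-\sum_k\int_{-\infty}^t(A''_k+\tilde A_k)(t,t')\,U(t')\,dt' .
\end{equation}

The term $A''_k$ is diagonal and supported in $|a|\le k$. For each color $c'$, an entry is a sum over $|b|\le k$ of Fourier multipliers applied to the processes $\xi^{c'}_{bb}$. These processes are independent and have bounded variances. By \eqref{eq:A2} and \eqref{eq:symbol} the multipliers are at most $Ck\log(2+k+|\omega|)/(\lambda_k+|\omega|)$. So this term is $\preceq k^{-1/2}$.

The term $\Delta_n\tilde A_k\Delta_lU$ contributes $\preceq k^{-2}\cdot k\theta_{kl}\theta_{kn}\,l^{1/2}\le k^{-1/2}\theta_{kn}$, by (b), (c), \eqref{eq:young} and \eqref{eq:schauder}. We use this for $l\le(kn)^{20}$. For larger $l$ we have $\Delta_n\tilde A_k\Delta_l=\Delta_nA_k\Delta_l$, and (a) and (c) give the bound $k^{3/2}l^{-1/2}$. Summing over $l$ and then over $k$ gives $\|\Delta_nf\|_+\preceq n^{-1/2}$.
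\end{proof}

At fixed scales, each object in these two lemmas is a uniformly convergent series of terms involving finitely many modes. Each term converges in $L^2$ as $N\to\infty$, because $s_a$, $r_a$ and $\hat D_{ab}$ converge. There is room in the H\"older exponents. So by interpolation each object converges in probability, in the norm in which it was estimated.

Summing over the scales, we obtain a random variable $\mathcal X$ with bounded moments such that all the estimates $X\preceq Y$ in the two lemmas hold on $[0,t_*+1]$ in the form $X\le\mathcal X\mathsf K^{O(\eps)}Y$. Let $L_0$ be a large constant, fixed below. We define $L_*$ as the smallest scale above $\max(L_0,\mathcal X^{1/\eps})$ such that \eqref{eq:sharp} holds for all $k\ge L_*$. All its moments are bounded uniformly in $N$.

\subsection{One time window}\label{ss:window}

This subsection is deterministic. Let $L\ge L_*$ and $0\le t_0\le t_*$, and set
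\[
T=1/\lambda_L,\qquad J=[t_0,t_0+T],\qquad\delta=\beta_L^{-1/2},\qquad\kappa_k=k/L .
\]
We merge the low slices: here $\Delta_L$ means $P_L$, and all scales are at least $L$. The bounds on $\Delta_kH_\tau$ and \eqref{eq:schauder} remain true on $J$, because $\lambda_LT=1$. Define
\[
|x|_L=\sup_k\kappa_k^{9/10}|\Delta_kx|,\qquad\|v\|_V=T\sup_k\kappa_k^{1/10}\|\Delta_kv\|_8,\qquad\|w\|_W=\frac1L\sup_k\kappa_k^{2/3}\|\Delta_kw\|_+ .
\]
Call a tensor $x$ \emph{$L$-good} if $|x|\le\eta^2L$ and $|x|_L\le\eta L$. We choose $\eta$ small, and then $L_0$ and $N_0$ so large that $\delta\le\eta^7$. The constants in this subsection do not depend on $\eta$. Write $w_0=w(t_0)$ and $Hw_0(t)=H_{t-t_0}w_0$.

\begin{prop}\label{prop:window}
Suppose that $w_0$ is $L$-good.
\begin{enumerate}
\item[(a)] $\|v\|_V+\|w\|_W\le C\eta$, and $\bigl\|\,|w-Hw_0|_L\bigr\|_8\le C\eta^3L$.
\item[(b)] On the second half of $J$ we have $|w|\le|w_0|\,(1+c|w_0|^2/L^2)^{-1/2}+C\delta L$.
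\item[(c)] For two good initial values, $\|v-v'\|_V+\|w-w'\|_W\le C|w_0-w'_0|_L/L$.
\end{enumerate}
\end{prop}

\begin{proof}
Introduce
\begin{gather*}
\cN=\cI[(v+U)\cdot(w+y)],\qquad F=f+M(w+y)+2M(z,Hw_0-\cN),\\
\cR v(t)=\sum_{k,l}\int_{t_0}^t\bigl(A_k(t,t')-1_{l<k}\,\pi_k(t-t')\bigr)\Delta_lv(t')\,dt' .
\end{gather*}
Insert Duhamel's formula for \eqref{eq:w} in the term $2M(z,w)$ of \eqref{eq:v}. We obtain the equivalent system
\begin{equation}\label{eq:fixed}
w=Hw_0-\cI(v\cdot z)-\cN,\qquad\Delta_nv=D_n^{-1}\Delta_n(F-\cR v).
\end{equation}
We estimate its right hand side for $\|v\|_V,\|w\|_W\le1$.

\medskip\noindent\emph{The equation for $w$.} Lemmas \ref{lem:gauss} and \ref{lem:trees} give, in the norms of $J$ and with a power of $L$ to spare,
\[
T\|\Delta_kU\|_-+\frac TL\|\Delta_k(U\cdot y)\|_-\le C\delta\kappa_k^{3/5},\qquad\frac{\|\Delta_ky\|_+}L+\frac{\|\Delta_kf\|_+}{L^2}\le C\delta\kappa_k^{-2/5}.
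\]
By \eqref{eq:sharp}, $|z^{kl}|\le C\delta L\kappa_k\theta_{kl}$. Since $\lambda_kT\ge\kappa_k^2$, it follows from \eqref{eq:supp}--\eqref{eq:schauder} that
\begin{gather}
\kappa_k^{7/10}\|\Delta_k\cI(v\cdot z)\|_++\kappa_k\|\Delta_k\cI(v\cdot z)\|_8\le C\delta L\|v\|_V,\label{eq:vz}\\
\kappa_k^{4/3}\|\Delta_k\cN\|_+\le CL\bigl(\delta+\|v\|_V\|w\|_W\bigr).\label{eq:N}
\end{gather}
In $\Delta_k(U\cdot w)$ the sum over the slices $l>k$ of $U$ converges because $3/5<2/3$. We also have $\kappa_k^{7/10}\|\Delta_kHw_0\|_+\le C|w_0|_L$.

\medskip\noindent\emph{The source $F$.} Extend functions by zero before $t_0$ and put
\[
[Y]_n=\|Y\|_8+\sup_{h>0}\,(\lambda_nh)^{-\eps}\|Y-Y(\cdot-h)\|_8 .
\]
The jump at $t_0$ costs only $(h/T)^{1/8}$, so $[Y]_n\le C\|Y\|_+$. By Lemma \ref{lem:volterra},
\begin{equation}\label{eq:Dinv}
\|D_n^{-1}Y-Y/g_n\|_8\le C[Y]_n,\qquad\|D_n^{-1}Y\|_8\le C\beta_n[Y]_n .
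\end{equation}
In $\Delta_nM(w+y)$ one of the two factors lies in a slice at least $n$. The heat flow gains $\kappa_k^{-1/4}$ in the norm $\|\cdot\|_8$. So \eqref{eq:supp}, \eqref{eq:sharp} and \eqref{eq:N} give
\[
\bigl[\Delta_nM(z,\Delta_k(Hw_0-\cN))\bigr]_n\le C\delta L^2\kappa_k^{-3/20}\,\theta_{kn}\,(\lambda_{k\vee n}/\lambda_n)^\eps .
\]
Summing over $k$, we find
\begin{equation}\label{eq:F}
[\Delta_n(F-M(w))]_n\le C\delta L^2\kappa_n^{-1/7},\qquad[\Delta_nM(w)]_n\le CL^2\|w\|_W^2\,\kappa_n^{-1/7}.
\end{equation}

\medskip\noindent\emph{The marginal term $\cR$.} We claim that
\begin{equation}\label{eq:kernel}
\|\Delta_n(A_k-1_{l<k}\pi_k)\Delta_l\|\le C\,\frac{\lambda_k}{\beta_k^2}\,\theta_{lk}\,\theta_{kn}^{4/5}\,e^{-c\lambda_k\tau},
\end{equation}
and that an increment $h$ in $t$ gains a factor $(\lambda_{k\vee n}h)^\eps$. For $l\ge k$ this follows from \eqref{eq:supp} and \eqref{eq:sharp}. For $l<k$ we treat the three parts of $A_k$.
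\begin{itemize}
\item In \eqref{eq:A1} both indicators equal $1_k(q)$. Each term multiplies $u$ on the left and on the right by diagonal matrices. Replacing $s_a$ and $s_b$ by zero produces $\pi_k$, with relative error $O(\lambda_l\tau+\lambda_l/\lambda_k)$. So $A'_k-\pi_k$ has norm at most $C(l/k)^2k^2\beta_k^{-1}e^{-c\lambda_k\tau}$.
\item The sum in \eqref{eq:A2} has at most $Clk^3$ terms. So $A''_k$ has norm at most $C(l/k)k^2\beta_k^{-1}e^{-c\lambda_k\tau}$.
\item The part $\tilde A_k$ is covered by Lemma \ref{lem:gauss}(b), since $\mathcal X\le k^\eps$ and $k^{-1/2}\le\theta_{lk}$.
\end{itemize}
The first two parts vanish for $n>k$, and a time derivative costs a factor $\lambda_k$ in them. This proves the claim.

Now integrate \eqref{eq:kernel} in time and sum over $l$. We get
\begin{equation}\label{eq:R}
T\beta_n[\Delta_n\cR v]_n\le C\|v\|_V\sum_k\frac{\beta_n}{\beta_k^2}\,\theta_{kn}^{4/5}\Bigl(\frac{\lambda_{k\vee n}}{\lambda_n}\Bigr)^{\eps}\kappa_k^{-1/10}\le C\delta^2\|v\|_V\,\kappa_n^{-1/10}.
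\end{equation}
No power of $T$ is gained here. The small factor is the running coupling $\delta^2\asymp g_L$.

\medskip\noindent\emph{Contraction.} Note that $TL^2\beta_n\le C\kappa_n^\eps$. By \eqref{eq:vz}--\eqref{eq:R}, the right hand side of \eqref{eq:fixed} is a polynomial of degree two in $(v,w)$. Its constant term has norm at most $C(\eta+\delta)$, its linear part at most $C\delta$, and its quadratic part at most $C$. It is therefore a contraction on a ball of radius $C\eta$.

The fixed point solves \eqref{eq:w} and \eqref{eq:v}, so it is our solution. It satisfies $\|v\|_V\le C\eta^2$. With \eqref{eq:vz} and \eqref{eq:N} this proves (a). Part (c) follows because the map is affine in $w_0$.

For later use, note that the argument also works with the exponents $1/8$ and $7/10$ in place of $1/10$ and $2/3$.

\medskip\noindent\emph{The maximum principle.} By \eqref{eq:af}, $|1/g_n-1/g_L|\le C\log\kappa_n$. So \eqref{eq:Dinv}, \eqref{eq:F} and \eqref{eq:R} give $\|v-M(w)/g_L\|_V\le C\delta$. Consequently
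\[
\bigl|w-Hw_0+g_L^{-1}\cI(M(w)\cdot w)\bigr|\le C\delta L\qquad\text{on }J .
\]
Let $x$ solve the noiseless equation $\partial_tx=-(s+M(x)/g_L)\cdot x$ with $x(t_0)=w_0$. The colors other than $c$ act on $x^{[c]}$ from the right by a positive matrix. Hence, as Hermitian matrices,
\[
\partial_tM^c(x)\le-sM^c(x)-M^c(x)s-2M^c(x)^2/g_L .
\]
Evaluate this on a top eigenvector. The largest eigenvalue $\ell$ satisfies $\partial_t\ell\le-2\ell^2/g_L$ almost everywhere. So
\[
|x(t)|\le|w_0|\bigl(1+2(t-t_0)|w_0|^2/g_L\bigr)^{-1/2}.
\]
Since $TL^2/g_L\asymp1$, Gronwall's lemma gives $|w-x|\le C\delta L$ on $J$. This proves (b).
\end{proof}

\subsection{The final bound}\label{ss:final}

Let $w_0$ be $L$-good. On the second half of $J$ we have $|Hw_0|_L\le C|w_0|$. By Proposition \ref{prop:window}(a) and Markov's inequality,
\[
|w(t)|_L\le C\eta^2L\le\eta L/8
\]
for nine tenths of the times in that half. Start a new window at such a time.

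By Proposition \ref{prop:window}(b), each step lowers $|w|/L$ by at least $c\eta^6$ as long as this ratio exceeds $\eta^2/2$. Once below that value, it stays below. In particular $w$ is $L$-good at every restart. We also have $|x|_{L/2}\le4|x|_L$. So after a bounded number of steps $w$ is $(L/2)$-good.

At fixed $N$, any initial value is $L$-good for all large $L$. Descending one scale at a time, we reach any given level $L\ge L_*$ in a time at most
\[
C\sum_{k>L}\lambda_k^{-1}\le CL^{-2}.
\]
From then on, every time up to $t_*$ lies in a window of level $L$ with a good initial value. There $|w|\le CL$. This proves Theorem \ref{thm:dyn}(i).

We take $L_0$ so large that the level $L_*$ is reached before time $1$. If $t_*\ge2$, Proposition \ref{prop:window}(a) then also gives
\begin{equation}\label{eq:int}
\int_1^2|w(t)|_1\,dt\le CL_*^2 ,
\end{equation}
where $|\cdot|_1$ is the norm $|\cdot|_L$ with $L=1$.

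\subsection{Removing the cutoff}\label{ss:limit}

Extend all arrays by zero, and consider two cutoffs $N,N'$. Fix $L$ so large that the initial values are $L$-good. We work on the event that $L_*\le L$ for both cutoffs. Its probability is as close to $1$ as we wish, uniformly in $N$ and $N'$.

Take a window in which both initial values are good. Let $\Gamma$ and $\Gamma'$ be the two maps \eqref{eq:fixed}, each preceded by restriction to its cutoff. Let $(v,w)$ and $(v',w')$ be their fixed points. The distance between these is at most twice the norm of $(\Gamma-\Gamma')(v',w')$.

The pair $(v',w')$ is bounded in the norms with exponents $1/8$ and $7/10$. So the terms of $\Gamma$ and $\Gamma'$ that involve a slice above $K$ contribute $O((L/K)^{c})$. The remaining terms are finite in number. In them $s$ and $\pi_k$ converge, and the random coefficients converge in probability. The operators $D_n^{-1}$ converge in norm from $[\cdot]_n$ to $\|\cdot\|_8$, by Lemma \ref{lem:volterra} and dominated convergence. Hence
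\[
\|v-v'\|_V+\|w-w'\|_W\le C|w_0-w_0'|_L/L+o(1).
\]
Here $o(1)$ tends to zero in probability as $N,N'\to\infty$, uniformly in the position of the window and in the good initial values.

By \eqref{eq:vz} and \eqref{eq:N}, the same bound holds for the average of $|w-w'|_L/L$ over the second half of the window. We can thus restart at a time when both solutions are good and $|w-w'|_L\le C|w_0-w'_0|_L+o(1)$.

At most $2t_*\lambda_L+1$ windows cover $[0,t_*]$, and at time zero $|w-w'|_L\to0$. So $w$ and $v$ are Cauchy in probability. The processes $z$, $y$ and $U$ converge by subsection \ref{ss:gauss}. This proves Theorem \ref{thm:dyn}(ii).

\subsection{Equilibrium}\label{ss:eq}

\noindent\emph{Mixing.} Take $t_*=3$. Let $\psi,\psi'$ start from $x,x'$, with the same noise. Recall that $|\cdot|$ and $|\cdot|_L$ are bounded by $C|\cdot|_1$. By \eqref{eq:int} there are a deterministic time $t_1\in[1,2]$ and a scale $L$ such that, with probability at least $1/2$, we have $L_*\le L$ and both $w(t_1)$ and $w'(t_1)$ are $L$-good. The scale $L$ does not depend on $N$, $x$ or $x'$. Call this event $\Omega$.

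Let $\psi^\alpha$ be the solution that starts at time $t_1$ from $\alpha\psi(t_1)+(1-\alpha)\psi'(t_1)$. Consider the process which equals $\psi'$ before $t_1$, equals $\psi^{(t-t_1)/T}(t)$ on $[t_1,t_1+T]$, and equals $\psi$ afterwards. It solves \eqref{eq:langevin} with the additional adapted drift $T^{-1}\partial_\alpha\psi^\alpha$ on $[t_1,t_1+T]$.

Goodness is a convex condition, so Proposition \ref{prop:window}(c) applies on $\Omega$. It bounds the $\ell^2$ norm of the drift by
\[
CLT^{-1}\sum_{k\ge L}k^{1/2}\kappa_k^{-2/3}<C_1 ,
\]
with $C_1$ independent of $N$. Switch the drift off when its norm reaches $C_1$, and call the resulting solution $\hat\psi$. On $\Omega$ we have $\hat\psi(3)=\psi(3)$. By Girsanov's theorem and the Cauchy--Schwarz inequality, for every Borel set $E$,
\[
\mathbb P(\hat\psi(3)\in E)^2\le C\,\mathsf P^N_3(x',E).
\]
So $\mathsf P^N_3(x,E)\ge3/4$ implies $\mathsf P^N_3(x',E)\ge1/(16C)$. Hence $\mathsf P^N_3(x,E)-\mathsf P^N_3(x',E)\le1-c$ in all cases. Iterating proves Theorem \ref{thm:eq}(i).

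\medskip\noindent\emph{The limit measure.} Take the solutions of Theorem \ref{thm:dyn}(ii). Their initial values depend only on the past of the noise. So the law of $\psi(t+\cdot)$ is within $Ce^{-ct}$ of the stationary law, uniformly in $N$. For each $t$ it converges as $N\to\infty$. The stationary laws are therefore Cauchy in the Prokhorov metric, and in particular $\nu_N\to\nu$. The bound in total variation passes to weak limits.

Next start from $\nu_N$, independently of the noise. By Theorem \ref{thm:dyn}(i) all moments of $\psi_p(1)$ are bounded. Hence the Schwinger functions converge.

The semigroup is self-adjoint in $L^2(\nu_N)$. By (i), the spectral measure of a bounded centered function has no mass below $c$. Such functions are dense among the centered ones. This gives a Poincar\'e inequality uniform in $N$, which passes to the limit. Theorem \ref{thm:eq}(ii) is proved.

\medskip\noindent\emph{The constraints.} Again start from $\nu_N$. On the event $L_*\le L$, cover $[1,2]$ by good windows of level $L$. Let $\max(|a|,|b|,L)\le K\le N$. Let $Y_K$ be the difference of the two sides of \eqref{eq:constraint}, at cutoff $N$. Write $\xi^{>K}$ and $\Pi^{>K}$ for the sums restricted to $|q|>K$. With $x=(1-P_K)(y+w)$, the definition of $\sigma$ gives
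\[
Y_K=\bigl[(U+v)/B-\xi^{>K}-2M(z,x)-M(x)\bigr]_{ab}.
\]
Use the decompositions \eqref{eq:f} and \eqref{eq:fixed}, restricted to the slices $k>K$. On each window,
\[
Y_K=\bigl(U_{ab}/B+\Pi^{>K}_{ab}*U_{ab}\bigr)-\xi^{>K}_{ab}+D_Kv_{ab}+O(K^{-c}).
\]
The remainder is measured in $\|\cdot\|_8$ and in probability, at fixed $L$.

Now $\|D_Kv_{ab}\|_8\le g_K\|v_{ab}\|_8$ and $\E|\xi^{>K}_{ab}|^2\le Cg_K$. The bracket is a Fourier multiplier applied to $\xi_{ab}$. All terms of $\hat D_{ab}(\omega)$ lie in one quadrant, so this multiplier has modulus at most $1$. By \eqref{eq:symbol} it is also at most $C_{ab}\,g_K\log(2+|\omega|)$. Since $\sum_q\jb q^{-4}\log^{-2}\jb q<\infty$, the variance of the bracket tends to zero as $K\to\infty$, uniformly in $N\ge K$.

The law of $Y_K(t)$ does not depend on $t$. Letting $N$, $K$ and $L$ tend to infinity in this order proves \eqref{eq:constraint}.

Suppose that $\nu$ were Gaussian. It is invariant under diagonal unitary matrices of each color, so the $\psi_p$ would be centered and independent. A series of independent variables with a constant sum has constant terms. By \eqref{eq:constraint} with $a=b=0$, each $|\psi_{0q}|$ would be constant, hence zero. Then \eqref{eq:constraint} would say that $\sum_qG_{0q}$ converges, which is false. This completes the proof of Theorem \ref{thm:eq}. \hfill$\Box$

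\section{Conclusion}

The intermediate field and the momentum slices of \cite{GR} are enough to treat a just renormalizable model, once they are applied to its dynamics. Asymptotic freedom enters three times. It makes the bubble $\sum_qs_q^{-2}$ finite. It makes the marginal operator \eqref{eq:R} a contraction. It also makes large fields classical, so that the maximum principle applies to them. Only the coupling above the random scale $L_*$ has to be small, which is why $\Lambda$ is arbitrary.

We have worked on a fixed torus, with real parameters and a cubic cutoff. Pathwise convergence is proved for initial data with the small scale structure of equilibrium, whereas the bounds and the mixing hold for all data. We have not studied the Markov property of the limit. The proof depends on the fact that the divergent graphs are melonic, and it does not apply as it stands to models with planar divergences.

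\section*{Appendices}
\appendix

\section{The Melonic Equation}

We prove Proposition \ref{prop:bare}. Fix a mass parameter $m\in\mathbb R$ and an infrared scale $Q$ with $Q^2\ge-4m$. Using a regulator of the type in \cite{Lit}, put
\[
e_a=a^2+m+\tfrac12(Q^2-a^2)_+,\qquad e_q=\sum_{i=1}^4e_{q_i},\qquad\Phi(e)=2\sum_{q\in I_N^4}(e+e_q)^{-3}.
\]
Assume $1\le e_0\le N^2$, and let $e\ge e_0$. Unless stated otherwise, constants in this appendix are universal.

We have $e_a=a^2+O(e_0)$ and $e+e_q\asymp e+q^2$. So $\Phi(e)\le C/e$, and $\Phi(e)\ge c/e$ for $e\le2N^2$. Inserting the weight $(1+e_q/e)^{1/2}$ in the sum changes $\Phi$ by at most a constant factor.

\medskip\noindent\emph{Existence.} For small $g>0$ we solve on $[e_0,\infty)$
\begin{equation}\label{eq:ode}
h''(e)=2\sum_q\Bigl(\frac{h'(e)}{h(e)+h_q}\Bigr)^3,\qquad h_q=\sum_ih(e_{q_i}),\qquad h(e_0)=\frac{e_0}g,\qquad h'(e_0)=\frac1g .
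\end{equation}
Consider the functions with these initial values and with $\Phi/2\le h''\le2\Phi$. They satisfy
\[
h(x)=xh'(e)+\chi(x,e),\qquad\chi(x,e)=x\int_e^xh''(t)\,dt-\int_{e_0}^xth''(t)\,dt,
\]
and $-C(x+e)\le\chi(x,e)\le Cx\log(2+x/e)$. Hence $h(e)+h_q=h'(e)(e+e_q)\varrho_q$, where
\[
\varrho_q\ge1/2,\qquad|\varrho_q-1|\le C\log(2+e_q/e)/h'(e).
\]
The right hand side of \eqref{eq:ode} is thus $\Phi(e)(1+O(1/h'(e)))$. The class is preserved when $g$ is below a universal constant $g_*$.

Let $d=\sup e^{3/4}|h''-\tilde h''|$. Then $|h'-\tilde h'|\le4de^{1/4}$ and $|h-\tilde h|\le4de^{5/4}$. Each ratio in \eqref{eq:ode} is at most $2/(e+e_q)$ and changes by at most $Cgd(e+e_q)^{-3/4}$. The sum changes by at most $Cgde^{-3/4}$, so the map is a contraction.

Raising the cutoff above $N$ adds at most $C/(e+N^2)\le Ce^{-3/4}N^{-1/2}$ to the sum. So the solutions converge as $N\to\infty$, and the limit is continuous in $g$.

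\medskip\noindent\emph{Admissibility.} Set $B=h'(\infty)$. Integrating \eqref{eq:ode} once gives $1/h'=1/B+\sum_q(h+h_q)^{-2}$. Multiplying by $h'$ and integrating again gives
\[
\frac{h(e)}B-\sum_q\frac1{h(e)+h_q}=e+\mu-m
\]
for a constant $\mu$. With $s_a=h(e_a)$ we get $r_a=-\frac12(Q^2-a^2)_+$. The bounds \eqref{eq:adm} follow from $h''\asymp\Phi$ and $h\asymp eh'$, with constants depending on $g$, $m$ and $Q$.

\medskip\noindent\emph{The invariant scale.} Put $\omega(e)=(e_0/e)^{1/4}+(e/N^2)^{1/4}$. Comparing $\Phi$ with an integral gives $eh''(e)=\pi^2+O(1/h'(e)+\omega(e))$. Therefore
\[
\chi(x,e)=\pi^2x\bigl(\log(x/e)-1\bigr)+O\bigl((x+e)^{5/4}e^{-1/4}\,(1/h'(e)+\omega(e))\bigr).
\]
Expand \eqref{eq:ode} to first order in $\varrho_q-1$. In the first order term replace the sum by an integral, which by scaling is a universal multiple of $1/e$. For a universal constant $b$ we obtain
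\[
(h'-b\log h')'=\Phi+O\bigl(\Phi/h'^2+\Phi\min(1,\omega)/h'\bigr).
\]
The integral of the error over $[R,\infty)$ is $O(1/h'(R))$. Its total integral is therefore $O(g)$, and it converges as $N\to\infty$ to a continuous function of $g$. Moreover
\[
\int_{e_0}^\infty\Phi=\sum_q(e_0+e_q)^{-2}=\pi^2\log(N^2/e_0)+O(1),
\]
where the last term converges as $N\to\infty$.

So $B_N$ has the stated form. The scale $\Lambda$ is continuous in $g$ and satisfies
\[
2\pi^2\log\Lambda=\pi^2\log e_0-1/g-b\log g+O(1).
\]
Given $\Lambda$ and $m$, take $Q$ large. The intermediate value theorem then provides $g\in(0,g_*)$. \hfill$\Box$

\section{Young Integrals and Random Matrices}

Inequality \eqref{eq:young} is Young's estimate \cite{You} for the integral of a H\"older function of exponent $\eps$ against one of exponent $1-\eps/2$.

The first bound in \eqref{eq:schauder} is the convolution inequality. For the second, let $F=\Delta_kF$ and $\Psi(t')=\int_{t'}^tF$. Integration by parts gives
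\[
\cI F(t)=H_{t-t_0}\Psi(t_0)+\int_{t_0}^ts\cdot H_{t-t'}\Psi(t')\,dt' .
\]
Suppose that $|\int_t^{t+h}F|\le ah^\gamma$. Then $|\cI F|\le Ca\lambda_k^{-\gamma}$, and the increments of $\cI F$ are at most $Ca\min(h,1/\lambda_k)^\gamma$. Take $\gamma=1-\eps/2$ or $\gamma=7/8$. The same proof applies to the scalar kernel $e^{-c\lambda_k\tau}$.

Let $X$ be a $d\times d'$ matrix with independent centered Gaussian entries of variance at most $\varsigma^2$. Then \cite[Theorem 4.4.5]{Ver}
\begin{equation}\label{eq:gmatrix}
(\E\|X\|^m)^{1/m}\le C\varsigma\bigl(\sqrt d+\sqrt{d'}+\sqrt m\bigr).
\end{equation}

Let $X=\sum_qX_q$ be a sum of independent centered matrices, and let $S_m$ denote the Schatten norm, $m\ge2$. The noncommutative Rosenthal inequality \cite{JX} states that
\[
(\E\|X\|_{S_m}^m)^{1/m}\le C_m\Bigl[\bigl\|\bigl(\textstyle\sum\E X_qX_q^*\bigr)^{1/2}\bigr\|_{S_m}+\bigl\|\bigl(\sum\E X_q^*X_q\bigr)^{1/2}\bigr\|_{S_m}+\bigl(\sum\E\|X_q\|_{S_m}^m\bigr)^{1/m}\Bigr].
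\]
Suppose that the entries of each $X_q$ are pairwise orthogonal and lie in the second Wiener chaos. Then the first two matrices on the right are diagonal, and the last term is controlled by hypercontractivity.

Let $d$ bound the dimensions and the number of summands. Let $\varsigma^2$ bound the sum of the variances along any row or column of $X$, and also each $\E\|X_q\|_{HS}^2$. Using a large Schatten exponent we get, for every $m$ and every $\alpha>0$,
\begin{equation}\label{eq:rosenthal}
(\E\|X\|^m)^{1/m}\le C_{m,\alpha}\,d^\alpha\varsigma .
\end{equation}

\end{document}
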